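\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
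\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}

\title[Duality of BPS categories in arbitrary characteristic]{Duality of BPS categories for Higgs bundles in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
P\u{a}durariu and Toda conjectured a symmetry of the BPS categories of $L$-twisted Higgs bundles on a complex curve of genus $g$, exchanging Euler characteristic and weight, and proved cases of it in rank two. We prove the symmetry in every rank over any noetherian base ring, with no condition on the residue characteristics, when $L$ is logarithmic of degree greater than $2g$ (three small cases in genus zero are excluded). This includes every $L$ of degree at least $\max\{4g-1,3\}$.

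The main step is the flatness of the Poincar\'e sheaf over the whole Hitchin base. We prove it by an induction which multiplies the level of theta functions by the characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g$, with geometrically connected fibers, over a noetherian ring $R$. Let $L$ be a line bundle of degree $l>2g-2$ on $C$. For $R=\mathbb{C}$, P\u{a}durariu and Toda \cite{PT} attached to a rank $r$, an Euler characteristic $\chi$ and a weight $w$ the \emph{quasi-BPS category}
\[
\bT^L(r,\chi)_w,
\]
and conjectured that Fourier--Mukai duality of spectral curves extends to an equivalence between such categories. The subject of this paper is the same statement over an arbitrary $R$. We allow $R=\bZ$, fields of characteristic two, and fields whose characteristic divides $r$.

\subsection{Quasi-BPS categories}
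Let $\cM(\chi)=\cM^L(r,\chi)$ be the stack of semistable Higgs bundles $(V,\theta\colon V\to V\otimes L)$ of rank $r$ and Euler characteristic $\chi$. It is smooth over $R$. Its moduli space $M(\chi)$ is projective over the Hitchin base $B$, which parametrizes spectral curves of arithmetic genus
\[
\gamma=1+r(g-1)+\tfrac{1}{2}lr(r-1).
\]
Over an algebraically closed field, a map $\nu\colon B\Gm\to\cM(\chi)$ is a decomposition $F=\bigoplus F_i$ of a Higgs bundle, where $F_i$ has rank $r_i$ and weight $\nu_i$. Set
\[
c_\nu=\frac{w}{r}\sum_i r_i\nu_i,\qquad n_\nu=l\sum_{i<j}r_ir_j|\nu_i-\nu_j|.
\]
We define $\bT^L(r,\chi)_w\subset\Perf(\cM(\chi))$ to be the subcategory of complexes $G$ such that
\begin{equation}\label{eq:window}
\mathrm{wt}(\nu^*G)\subset\left[c_\nu-\tfrac{1}{2}n_\nu,\ c_\nu+\tfrac{1}{2}n_\nu\right]\quad\text{for all }\nu.
\end{equation}
For $R=\mathbb{C}$ this is \cite[Definition 3.1]{PT}. If $\chi$ is prime to $r$, it is the whole weight $w$ part of $\Perf(\cM(\chi))$. The triple $(r,\chi,w)$ satisfies the \emph{BPS condition} if $\gcd(r,\chi,w+1-\gamma)=1$.

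\subsection{The conjecture}
\begin{conj}[{\cite[Conjecture 1.3]{PT} for $R=\mathbb{C}$}]\label{conj}
Under the BPS condition, there is an equivalence
\begin{equation}\label{eq:conj}
\bT^L(r,w+1-\gamma)_{-\chi+1-\gamma}\xrightarrow{\ \sim\ }\bT^L(r,\chi)_w.
\end{equation}
\end{conj}

It is proved in \cite[Theorems 1.7, 1.8]{PT} for $r=2$, either when $g=0$, or when $l>\max\{3g-2,2g\}$ and neither side has strictly semistable objects. The kernel is Li's extension \cite{Li} of the Poincar\'e sheaf of Arinkin \cite{Ar}. Toda \cite{T3} announces a proof, joint with P\u{a}durariu, for $r=2$, $l>2g$ and all $(\chi,w)$. In higher rank, duality holds for fine compactified Jacobians of reduced spectral curves \cite{Ar,MRV}. For $L=\Omega_C$, Toda \cite{T1,T2} proves the Dolbeault geometric Langlands conjecture over the locus of curves with type $A$ singularities.

The results of \cite{PT,T1,T2,T3} are in characteristic zero. The arguments of \cite{PT} depend on this in three places: Haiman's theorem on isospectral Hilbert schemes, dimension estimates for families of singular curves, and the linear reductivity of automorphism groups.

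\subsection{Main results}
Throughout the paper we assume that
\begin{equation}\label{eq:standing}
r\geq 2,\qquad l>2g,\qquad (r-1)l\geq 3.
\end{equation}
The last inequality only excludes $g=0$ with $(r,l)=(2,1),(2,2),(3,1)$. We call $L$ \emph{logarithmic} if on each geometric fiber it is isomorphic to $\Omega_C(D)$ for some reduced divisor $D$. By Bertini's theorem, this is automatic if $l\geq 4g-1$.

The Poincar\'e sheaf $\cP$ is the reflexive extension of the Deligne pairing of line bundles on spectral curves; see Subsections \ref{ss:poincare} and \ref{ss:families}.

\begin{thm}[Theorem \ref{thm:base}, Corollary \ref{cor:all}]\label{thm:main}
Let $R$ be any noetherian ring and let $L$ be logarithmic.
\begin{enumerate}
\item If $\chi$ or $w+1-\gamma$ is prime to $r$, then $\cP$ induces a $B$-linear equivalence \eqref{eq:conj}.
\item Suppose that $C(R)\neq\emptyset$. For every $(r,\chi,w)$ satisfying the BPS condition, there is a $B$-linear equivalence
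\[
\bT^L(r,\chi)_w\simeq\Perf(M(1)).
\]
In particular, Conjecture \ref{conj} holds over $R$.
\end{enumerate}
\end{thm}

For example, the conjecture holds over $\bZ$ for $C=\bP^1_{\bZ}$ and $L=\cO(l)$. Both statements remain true on an open neighborhood of the logarithmic pairs $(C,L)$. Thus they hold for a general $L$ of any degree allowed by \eqref{eq:standing}, on any curve over an algebraically closed field. The main ingredient is the following.

\begin{thm}[Theorem \ref{thm:flat}, Proposition \ref{prop:families}]\label{thm:introflat}
If $L$ is logarithmic, the sheaf $\cP$ on $\cM(\chi')\times_B\cM(\chi)$ is flat over both factors, for all $\chi,\chi'$.
\end{thm}

We do not obtain everything one would like. First, special non-logarithmic $L$ with $l<4g-1$ are not covered, so Theorem \ref{thm:main} does not contain all the rank two results quoted above. Second, the refined \cite[Conjecture 4.3]{PT} asks that \eqref{eq:conj} extend Mukai's transform on the smooth fibers. Part (1) proves this when one side is coprime, hence for all BPS triples if $r$ is a prime power. In the remaining cases our equivalence is a composition of Fourier--Mukai transforms and twists by line bundles, and we do not prove the refinement. We do not treat $L=\Omega_C$ or the $\mathrm{SL}/\mathrm{PGL}$ version.

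\subsection{Outline of the proof}
Flatness of $\cP$ amounts to local freeness of the Fourier--Mukai transforms $\cV_m$ of high powers of the theta bundle. The sheaf $\cV_1$ is explicit. On a smooth Jacobian in characteristic $p$, the bundle $\cV_{pm}$ is essentially the Frobenius direct image of $\cV_m$. This fails at nodal curves. We show, however, that $\Fr_*\cV_m$ \emph{deforms} to a sheaf from which $\cV_{pm}$ can be recovered. Frobenius is flat on a smooth variety, so local freeness passes from $m$ to $pm$. All computations take place in codimension at most two. Characteristic zero follows by openness.

Next, the fibers of $\cP$ are Hecke eigensheaves, and a wall-crossing argument shows that eigensheaves with different eigenvalues are orthogonal. This replaces the dimension estimates. Tilting modules replace linear reductivity.

Several ideas come from elsewhere. Bezrukavnikov and Kaledin \cite{BK} constructed vector bundles from deformations of $\Fr_*\cO$. The spectral description of connections in characteristic $p$ is due to \cite{BMR,BB,Gr}, and to \cite{Sc,dCZ} in the logarithmic case. Our deformation is modeled on Arinkin's construction \cite{Ar} and on Laumon's sheaf \cite{Lau1}. The vanishing lemma for strata is that of Teleman and Halpern-Leistner \cite{Te,HL}. The weight estimate is based on \cite[Proposition 5.1]{PT}. The compatibility of Poincar\'e sheaves with Hecke operators is also central to \cite{T1,T2}.

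\subsection{Notations and conventions}
Unless stated otherwise, $R=k$ is an algebraically closed field. An open subset is \emph{big} if its complement has codimension at least two. We abbreviate maximal Cohen--Macaulay to MCM. We write $\cG^\vee$ for the dual of a sheaf and $G^*$ for the derived dual of a perfect complex. In characteristic $p$, the relative Frobenius is $\Fr\colon X\to X^{(1)}$. For good filtrations and tilting modules, see \cite[II.4, II.E]{Ja}.

\section{Moduli stacks of Higgs bundles}

In this section, we collect the codimension estimates used later, define $\cP$, and prove two lemmas on extending sheaves.

\subsection{The stacks}\label{ss:stacks}
We identify a Higgs bundle with a pure sheaf $F$ on $S=\mathrm{Tot}_C(L)$. The Hitchin map to $B=\bigoplus_{i=1}^rH^0(L^i)$ takes the coefficients $a_i$ of the characteristic polynomial, and $\cC\subset S\times B$ is the universal spectral curve. For $F$ with spectral curve $\Gamma$, set
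\[
\deg F=\chi(F)+\gamma-1,\qquad \lambda(F)=\det R\Gamma(F),\qquad F^\dagger=\mathcal{H}om(F,\cO_\Gamma).
\]
We call $F$ \emph{invertible} if it is a line bundle on $\Gamma$. We write $F|_z$ for its fiber at $z\in\Gamma$, and $F_x$ for the fiber of the underlying vector bundle at $x\in C$. The universal sheaf is $\cE$. Fix $x_0\in C$ and set $\delta=\det\cE_{x_0}$.

We recall the GIT construction \cite{Si,La1}. For $n\gg0$, the spaces $H^0(F(nx_0))$ form a vector bundle $\cU$ on $\cM(\chi)$, of rank $N$ say. Its frame bundle is a scheme, affine over its GIT quotient $M(\chi)$. A positive power of $\Theta=\lambda^{-r}\otimes\delta^\chi$ descends to an ample line bundle on $M(\chi)$. Langton's semistable reduction theorem holds over any discrete valuation ring \cite{La2}.

Let $B^\el\subset B$ be the locus of integral curves; the superscript $\el$ denotes restriction to it. The compactified Jacobian and the Hilbert schemes $\Hilb^n$ of such a curve are integral local complete intersections, of dimensions $\gamma$ and $n$ \cite{AIK}.

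We also need slightly unstable objects. Let $\cH$ be the stack of Higgs bundles of rank $r$, of any degree, whose Harder--Narasimhan slopes satisfy $\mu_{\max}-\mu_{\min}\leq1$. It is of finite type in each degree and is preserved by $F\mapsto F^\dagger$.

\begin{lemma}\label{lem:codim}
\begin{enumerate}
\item In any rank $r\geq1$, the stack $\cH$ is smooth with trivial canonical bundle, and $\cH\to B$ is flat of relative dimension $\gamma-1$.
\item The evaluation $(x,F)\mapsto\theta(x)$ is a smooth map $C\times\cH\to[\mathfrak{gl}_r/(\GL_r\times\Gm)]$.
\item The complement of $B^\el$ has codimension $\geq3$. The curves singular over a given point of $C$, respectively over two given points, have codimension $\geq2$, respectively $\geq3$.
\item The invertible locus is big in $\cH$. Given a finite set $D\subset C$, every $F$ outside a subset of codimension $\geq3$ has an integral spectral curve and is invertible, except possibly at one node not lying over $D$.
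\end{enumerate}
\end{lemma}

\begin{proof}
The deformation complex is $\mathcal{E}nd\,V\to\mathcal{E}nd\,V\otimes L$. The obstruction to smoothness of the restriction of Higgs bundles to an effective divisor $\Sigma\subset C$ lies in the dual of $\Hom(F,F\otimes\Omega_C\otimes L^{-1}(\Sigma))$. As $l-2g+2\geq3$, this vanishes if $F\in\cH$ and $\deg\Sigma\leq1$, and if $F$ is semistable and $\deg\Sigma\leq2$. This proves (2), and that $\cH$ is smooth of dimension $lr^2$. The canonical bundle is a product of the trivial bundles $(\det\mathcal{E}nd\,\cE_x)^{\pm1}$.

For flatness we use Laumon's count \cite{Lau2}. For nilpotent $\theta$, let $\mathfrak{n}\subset\mathfrak{p}\subset\mathcal{E}nd\,V$ be the nilradical and the parabolic of the flag $\ker\theta^i$. The deformation complex $\mathfrak{p}\to\mathfrak{n}\otimes L$ of the corresponding stratum is generically surjective. Hence the stratum has dimension
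\[
\chi(\mathfrak{n}\otimes L)-\chi(\mathfrak{p})=r^2(g-1)+(l-2g+2)\operatorname{rk}\mathfrak{n}\leq\gamma-1.
\]
By scaling $\theta$, all Hitchin fibers have dimension at most $\gamma-1=lr^2-\dim B$. This gives (1).

The sums of spectral curves of ranks $r_1$ and $r_2$ have codimension $lr_1r_2\geq3$. Since $L$ is very ample, the curves singular at a given point of $S$ form an affine subspace of codimension three. So those singular over $x$ form an irreducible set of codimension $\geq2$. Its general member is \'etale over $x'\neq x$, because $a_{r-1}(x')$ and $a_r(x')$ can be varied while fixing $a_{r-1}(x)$ and the $1$-jet of $a_r$ at $x$. This proves (3).

For (4) we may work over $B^\el$, where restriction to divisors of degree two is smooth. The sheaf $F$ is invertible over $x$ if and only if the matrix $\theta(x)$ is regular. The $1$-jets with non-regular constant term form an irreducible set of codimension three, whose general member gives a single node. Letting $x$ vary gives codimension two. A special $1$-jet, a second non-regular point, or the condition $x\in D$ increases the codimension.
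\end{proof}

\subsection{The Poincar\'e sheaf}\label{ss:poincare}
For sheaves $E,F$ on the same spectral curve, one of which is invertible, set
\[
\langle E,F\rangle=\lambda(E\otimes F)\otimes\lambda(E)^{-1}\otimes\lambda(F)^{-1}\otimes\lambda(\cO_\Gamma).
\]
On invertible sheaves this is the Deligne pairing \cite{De}. It is symmetric and bimultiplicative, and $\langle E,\cO(Z)\rangle=\Nm_Z(E)$.

By Lemma \ref{lem:codim}, the stack $\cH\times_B\cH$ is a local complete intersection, and the locus where both sheaves are invertible is big. Let $\cP$ be the direct image of the Deligne pairing from this locus. It is coherent and reflexive. Reflexive sheaves are determined on a big open subset, so in families we have
\begin{equation}\label{eq:bilinear}
\cP(E,F\otimes A)\cong\cP(E,F)\otimes\langle E,A\rangle,\qquad\cP(E,F^\dagger)\cong\cP(E,F)^\vee
\end{equation}
for invertible $A$. We write $q$ for the projection to the second factor.

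\begin{lemma}\label{lem:chart}
Suppose that $F\in\cH$ has a reduced spectral curve and fails to be invertible exactly at nodes $z_1,\dots,z_s$. Then
\[
(A,z_1,\dots,z_s)\longmapsto A\otimes I_{z_1}^\dagger\otimes\cdots\otimes I_{z_s}^\dagger
\]
is a flat chart of $\cH$ at $F$, defined on an open substack of $\mathcal{P}ic(\cC/B)\times_B\cC^{\times_Bs}$. On this chart, $\cP\cong\langle\cE,A\rangle\otimes\bigotimes_i\cE|_{z_i}$. Consequently, over a neighborhood of $F$, the sheaf $\cP$ is MCM and $q$-flat with MCM fibers.
\end{lemma}

\begin{proof}
The source is Cohen--Macaulay of dimension $\dim\cH+s$. A point of the fiber over $F$ is given by an ordering of the nodes and a line in each of the planes $F|_{z_i}$. So the fiber has dimension $s$, and the map is flat. The displayed sheaf is flat over the first factor $\cH$ with MCM fibers, hence MCM. It agrees with $\cP$ on the big open subset where $E$ is invertible and all $z_i$ are smooth points, hence everywhere. The last assertion follows since $\cH$ is smooth and $q$ is flat.
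\end{proof}

\subsection{Two extension lemmas}
The first lemma is a standard consequence of \cite{SGA2}.

\begin{lemma}\label{lem:depth}
Let $X$ be an excellent Gorenstein scheme, $X_0=\{t=0\}$ a Cartier divisor, and $\cG$ a coherent reflexive sheaf on $X$. Let $Z\subset X_0$ be closed of codimension $\geq3$, and let $\cG_0$ be a coherent sheaf on $X_0$ of depth $\geq3$ along $Z$. Then any isomorphism $\cG/t\cong\cG_0$ over $X_0\setminus Z$ extends to $X_0$.
\end{lemma}

\begin{proof}
It extends to an injection $\cG/t\to\cG_0$. Localize at a generic point of the support of the cokernel, and let $U$ be the punctured spectrum. Since $H^1(U,\cG_0)=0$, multiplication by $t$ is surjective on $H^1(U,\cG)$. This module is finitely generated by Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA2}, as $\cG$ is reflexive and the local ring has dimension $\geq4$. So it vanishes, and $H^0(U,\cG)\to H^0(U,\cG_0)$ is surjective. This is a contradiction.
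\end{proof}

\begin{lemma}\label{lem:tensor}
Let $X$ be a regular noetherian $k$-scheme, and let $\cG_1,\cG_2$ be vector bundles of ranks $a,b>0$ on a big open subset $U$. If $\cG_1\otimes\cG_2$ extends to a vector bundle on $X$, then so does $\cG_1$.
\end{lemma}

\begin{proof}
We must show that the reflexive extension of $\cG_1$ is locally free, which is an \'etale local question. So assume that $\cG_1\otimes\cG_2$ is trivial. The factorization then gives a map $U\to\GL_{ab}/H$, where $H=(\GL_a\times\GL_b)/\Gm$. The target is affine because $H$ is reductive \cite{Ri}, so the map extends to $X$. Thus the $\mathrm{PGL}_a$-torsor of $\cG_1$ extends to $X$, and we may assume that it is trivial. Then $\cG_1$ is a sum of copies of one line bundle, which extends as $X$ is regular.
\end{proof}

\section{Quasi-BPS categories in arbitrary characteristic}

In this section, we prove Serre duality and a form of indecomposability for $\bT=\bT^L(r,\chi)_w$. Over $\mathbb{C}$, these are shown in \cite{PT} by other methods. We write $\cM=\cM(\chi)$ and $M=M(\chi)$.

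\subsection{Removing strata}
In this subsection $R$ is arbitrary. By a \emph{stratum} in a smooth stack $\mathcal{X}$ we mean a smooth closed substack $\cS$ with the structure of a vector bundle stack $\rho\colon\cS\to\cS_0$, together with a central cocharacter $\nu$ of the automorphism groups of $\cS_0$. We require that $\nu$ act with weight $1$ on the fibers of $\rho$, and with weight $-1$ on the normal bundle $N_\cS$ along the zero section.

\begin{lemma}[cf.\ \cite{Te,HL}]\label{lem:stratum}
Let $G\in\Perf(\mathcal{X})$. If the $\nu$-weights of $G|_{\cS_0}$ are less than $c=\operatorname{rk}N_\cS$, then $R\Gamma(\mathcal{X},G)\cong R\Gamma(\mathcal{X}\setminus\cS,G)$.
\end{lemma}

\begin{proof}
The local cohomology along $\cS$ has an exhaustive filtration with graded pieces
\[
G_j=G|_\cS\otimes\det N_\cS\otimes(\Sym^jN_\cS^\vee)^\vee[-c],\qquad j\geq0.
\]
These have negative weights on $\cS_0$. Locally $\rho$ is the quotient of an affine space by a vector group, and functions on both have weights $\leq0$. By the graded Nakayama lemma, the sections of $G_j$ on the affine space have negative weights. So does the cochain complex of the vector group with these coefficients. Hence $R\rho_*G_j$ has negative weights, and $R\Gamma(\cS,G_j)=0$.
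\end{proof}

Let $\bP\to\cM$ be the bundle of lines in $H^0(F\otimes L^n)$, for $n\gg0$. Call a point of $\bP$ stable if the line does not come from a proper subobject of $F$ of the same slope. This is GIT stability relative to $M$, and there are no strictly semistable points. The stable locus is a $\Gm$-gerbe, trivialized by the tautological line, over a scheme $J$ which is smooth over $R$ and projective over $B$. We obtain a map $J\to\cM$.

\begin{prop}\label{prop:serre}
The pull-back $\bT\to\Perf(J)$ is fully faithful. Under the BPS condition, for $G_1,G_2\in\bT$ we have
\[
R\Hom(G_2,G_1)[\gamma]\cong R\Hom_B(R\Hom(G_1,G_2),\cO_B)
\]
when $R$ is an algebraically closed field.
\end{prop}

\begin{proof}
Stratify the unstable locus of $\bP$ by the rank $r_1$ of the smallest subobject $F_1$ of the same slope from which the line comes. Put $F_2=F/F_1$, $\eta=lr_1r_2$ and $n_2=h^0(F_2\otimes L^n)$, and let $\nu$ act with weight $-1$ on $F_2$. Each piece is a stratum in the complement of those with smaller $r_1$. The fibers of $\rho$ are $R\Hom(F_2,F_1)[1]$. The normal bundle has the class of $R\Hom(F_1,F_2)[1]\oplus H^0(F_2\otimes L^n)$, so its rank is $\eta+n_2$. The weights of $G=G_1^*\otimes G_2$ lie in $[-\eta,\eta]$. Lemma \ref{lem:stratum} therefore gives $R\Gamma(\cM,G)=R\Gamma(\bP,G)=R\Gamma(J,G)$.

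A spectral curve $\Gamma'$ of rank $r'$ satisfies
\begin{equation}\label{eq:chiO}
\chi(\cO_{\Gamma'})=\frac{r'}{r}(1-\gamma)+\frac{l}{2}r'(r-r').
\end{equation}
So if the endpoints $-wr_2/r\pm\eta/2$ in \eqref{eq:window} were integers, then $(w+1-\gamma)r_2/r$ would be an integer. Since $\chi r_2/r$ is an integer, the BPS condition excludes this. Thus the weights of $G^*$ are less than $\eta$. As $\omega_{\bP/\cM}$ has weight $n_2$ and $\omega_\cM$ is trivial, the lemma also gives
\[
R\Gamma(\cM,G^*)=R\Gamma(\bP,G^*\otimes\omega_{\bP/\cM})[d]=R\Gamma(J,G^*\otimes\omega_J)[d],
\]
where $d$ is the relative dimension of $\bP\to\cM$. Now apply Grothendieck duality to $J\to B$, which has relative dimension $\gamma+d$.
\end{proof}

\subsection{Lifting from closed points}
Let $y\in\cM$ be a closed point, corresponding to a polystable object $F=\bigoplus V_i\otimes F_i$. Its automorphism group is $G_y=\prod\GL(V_i)$. We also write $y$ for its image in $M$.

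\begin{lemma}\label{lem:lift}
Let $\cM_1$ be the preimage of an affine \'etale neighborhood of $y\in M$, and let $G\in\Perf(\cM_1)$. Suppose that $G|_y$ is represented by a bounded complex of modules with good filtration, in degrees $\leq t$. Then $H^t(\cM_1,G)\to H^t(G_y,G|_y)$ is surjective.
\end{lemma}

\begin{proof}
Write $\cM_1=[\Spec A/\GL_N]$, and let $I\subset A$ be the ideal of the closed orbit $y$. Then $I^j/I^{j+1}$ corresponds to the $G_y$-module $\Sym^j\Ext^1(F,F)^\vee$, which has a good filtration \cite{Do}. Good filtrations are preserved by tensor products and force the vanishing of higher cohomology. Hence, with $H_j=H^{t+1}(\cM_1,G\otimes I^j)$, all maps $H_{j+1}\to H_j$ are surjective.

By \cite{TvdK}, if a reductive group acts on a finitely generated $k$-algebra, each cohomology group of a finitely generated equivariant module is finite over the invariants. Applied to the Rees algebra, this shows that $\bigoplus H_j$ is finite over $\bigoplus(I^j)^{\GL_N}$. So for $j\gg0$ the image of $H_j$ in $H_1$ lies in $\mathfrak{m}_yH_1$. By Nakayama's lemma $H_1$ vanishes at $y$, which proves the claim.
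\end{proof}

\begin{prop}\label{prop:indec}
Let $\bT=\bT_1\oplus\bT_2$ be an orthogonal decomposition. If $\bT_1$ contains a vector bundle $\cV$ of everywhere positive rank, then $\bT_2=0$.
\end{prop}

\begin{proof}
Suppose that $G\in\bT_2$ is non-zero at a closed point $y$. The characters of a maximal torus of $G_y$ allowed by \eqref{eq:window} form a finite saturated set. Hence $G|_y$ is represented by a minimal bounded complex of tilting modules whose weights are allowed. Let $T_y$ be its top term, in degree $t$. By minimality, $T_y[-t]\to G|_y$ is non-zero.

Every tilting $G_y$-module is a summand of the fiber at $y$ of a sum of tensor products of exterior powers of $\cE_{x_0}$ and $\cE_{x_0}^\vee$. By Lemma \ref{lem:lift} and lifting of idempotents, $T_y$ extends to a vector bundle $T$ over an \'etale neighborhood of $y\in M$. By the same lemma, the above map lifts to $\phi\colon T[-t]\to G$.

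Now base change to $\widehat{\cO}_{M,y}$. Let $\widehat{\bT}$ be the category of perfect complexes on the resulting stack which satisfy \eqref{eq:window} at $y$. Let $K_j$ be the Koszul complex of the $j$-th powers of a set of generators of $\mathfrak{m}_y$. For $H\in\widehat{\bT}$, the complex $H\otimes K_j$ is supported over $y\in M$, so it defines a perfect complex on $\cM$. It lies in $\bT$, because a graded object over $y\in M$ specializes to a polystable graded object. Moreover
\[
\Hom(H',H)=\varprojlim_j\Hom(H',H\otimes K_j),
\]
as all $\Ext^i(H',H)$ are finite over $\widehat{\cO}_{M,y}$. Therefore the projector $\epsilon$ onto $\bT_2$, which is a natural endomorphism of the identity of $\bT$, induces a natural endomorphism of the identity of $\widehat{\bT}$. It is compatible with the restriction $\bT\to\widehat{\bT}$.

The images of all maps $\cV\to T$ generate $T$ over $B^\el$, where $\cM\to M$ is a gerbe. Since $\epsilon_\cV=0$ and $T$ is torsion-free, we get $\epsilon_T=0$. Then $\phi=\epsilon_G\phi=\phi\,\epsilon_T=0$, a contradiction.
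\end{proof}

\section{Flatness of the Poincar\'e sheaf via Frobenius}

In this section, we prove Theorem \ref{thm:introflat}. Until Subsection \ref{ss:families}, the field $k$ has characteristic $p>0$ and $L=\Omega_C(D)$ with $D$ reduced.

\subsection{Transforms of theta bundles}
\begin{defn}
A coherent sheaf defined on an open subset of a regular stack $X$ is \emph{good} at $x\in X$ if, on a neighborhood of $x$ minus a closed subset of codimension $\geq3$, it is defined and is the restriction of a vector bundle on that neighborhood.
\end{defn}

Equivalently, near $x$ the sheaf is locally free outside codimension three and its reflexive extension is locally free. Goodness is an open condition, and it can be checked after a flat base change between regular stacks.

Fix $b\geq0$ distinct points $x_1,\dots,x_b\in C\setminus D$, and put $W=\bigotimes_i\cE_{x_i}$. For $m\geq1$, define a sheaf on $\cH^\el$ by
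\[
\cV_m=R^\gamma q_*(\lambda^m\otimes W\otimes\cP),\qquad q\colon\cH^\el\times_B\cH^\el\to\cH^\el.
\]
Here $\lambda$ and $W$ are taken on the first factor. For reasons of scalar weight, only the component with $m\chi(E)+b+\deg F=0$ contributes. As a top direct image, $\cV_m$ commutes with base change.

\begin{prop}\label{prop:good}
If $m$ is a power of $p$, then $\cV_m$ is good at every point of $\cH$.
\end{prop}

The proof occupies the next three subsections.

\subsection{Level one}
\begin{lemma}\label{lem:one}
The sheaf $\cV_1$ is good at every point of $\cH$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\Gamma$ be an integral spectral curve and $z\in\Gamma$. We claim that $h^\gamma(\lambda\otimes\cE|_z)\leq1$ on the compactified Jacobian of sheaves with $\chi=-1$. Its dualizing sheaf is trivial by Lemma \ref{lem:codim}(1), so we must bound the space of maps $\sigma\colon\lambda\otimes\cE|_z\to\cO$.

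Take $n\gg0$ and a line bundle $A$ with $\chi(A)=-n-1$. Then $G=A^{-1}\otimes\omega_\Gamma\otimes I_z$ has $h^0(G)=n$. Let $\Gamma^\circ\subset\Gamma$ be a smooth affine open subset, and consider the dominant map $Z\mapsto A(Z)$ on $\Sym^n\Gamma^\circ$. It pulls $(\lambda\otimes\cE|_z)^\vee$ back to the line bundle with fibers $\det H^0(G|_Z)$. Thus $\sigma$ is determined by an element of $\bigwedge^nH^0(\Gamma^\circ,G)$.

Fix general $z_2,\dots,z_n$. The map $z_1\mapsto A(z_2+\dots+z_n)\otimes I_{z_1}^\dagger$ is defined on all of $\Gamma$. It pulls $\lambda$ back to $A\otimes\omega_\Gamma^{-1}(z_2+\dots+z_n)$ and $\cE|_z$ back to $I_z^\dagger$. So in each variable our tensor is a section of $G$ on all of $\Gamma$. It therefore lies in the line $\bigwedge^nH^0(\Gamma,G)$, as claimed.

For smooth $\Gamma$, equality holds. Since $\cC^\el$ is reduced, $R^\gamma q_*(\lambda\otimes\cE|_z)$ is a line bundle on $\cC^\el$. Taking $z$ smooth and translating, the top direct image of $\lambda$ from the component $\chi=0$ is a line bundle on $B^\el$. It is trivial, as $B^\el$ is open in an affine space.

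\emph{Step 2.} Let $\widetilde{B}\to B$ be the finite flat cover parametrizing points $z_i\in\Gamma$ over $x_i$, for $1\leq i\leq b$. Then $\cV_1$ is the direct image of the sheaf
\[
\widetilde{\cV}=R^\gamma q_*\Big(\lambda\otimes\cP\otimes\bigotimes\cE|_{z_i}\Big)\quad\text{on }\cH^\el\times_B\widetilde{B}.
\]
By Lemma \ref{lem:codim}, outside codimension three, either $F$ is invertible and at most one $z_i$ is singular, or all $z_i$ are smooth and $F$ is non-invertible at just one node. In both cases Lemma \ref{lem:chart} shows that, locally in the flat topology, $\cP\otimes\bigotimes\cE|_{z_i}\cong\langle\cE,A\rangle\otimes\cE|_z$ with $A$ invertible. Translating $E$ by $A$ and using Step 1, we see that $\widetilde{\cV}$ is invertible outside codimension three.

On the big open subset where $F$ is invertible and the $z_i$ are smooth, put $F'=F(\sum z_i)$. Then $\lambda(E)\otimes\langle E,F'\rangle=\lambda(E\otimes F')\otimes\lambda(F')^{-1}\otimes\lambda(\cO_\Gamma)$, whence
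\[
\widetilde{\cV}\cong\lambda(F')^{-1}\cong\lambda(F)^{-1}\otimes\bigotimes(F^\dagger\otimes\omega_\Gamma)|_{z_i}.
\]
The sheaf $\omega_\Gamma$ is pulled back from $C$. So $\cV_1$ agrees on a big open subset with $\lambda(F)^{-1}\otimes\bigotimes(F^\dagger)_{x_i}$, which is a vector bundle on all of $\cH$.
\end{proof}

\subsection{A deformation of the Frobenius direct image}
Let $\cA$ be the sheaf of algebras generated by $\cO_C[\hbar]$ and $L^{-1}=T_C(-D)$, with relations $\xi f-f\xi=\hbar\,\xi(f)$. The central elements $\xi^p-\hbar^{p-1}\xi^{[p]}$ make $\cA$ a locally free algebra of rank $p^2$ on $S^{(1)}\times\bA^1$, and $\cA/\hbar=\Fr_*\cO_S$; see \cite{BMR,La2}.

An $\cA$-module $\bE$ which is a vector bundle of rank $r$ on $C$ is a logarithmic $\hbar$-connection. The characteristic polynomial of its $p$-curvature descends to a point of $B^{(1)}$, and $\bE$ is a sheaf on the corresponding spectral curve in $S^{(1)}$. The moduli space of semistable $\hbar$-connections of fixed degree is proper over $B^{(1)}\times\bA^1$. For these facts see \cite{LP,La2,dCH}.

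Let $\cN\to(B^\el)^{(1)}\times\bA^1$ be the stack of $\hbar$-connections with integral spectral curve. They are all stable, so in each degree $\cN$ is a $\Gm$-gerbe over a proper scheme over this base. Its fiber at $\hbar=0$ is $\cH^\el$, mapping to $B^{(1)}$ by the Hitchin map followed by $\Fr$. There the universal sheaf is $\bE=\Fr_*\cE$, with $\Fr$ the Frobenius relative to $\cH^\el$. Along $\hbar=0$ the obstruction spaces vanish, so $\cN$ is smooth over $\bA^1$, and hence flat over $B^{(1)}\times\bA^1$ of relative dimension $\gamma-1$.

For $n\gg0$, let $Y$ be the space of pairs $(F,s)$, where $F\in\cH$ has degree $n$ and $s\in H^0(F)$ is not killed by any non-zero endomorphism of $F$. It is a smooth algebraic space, and maps smoothly onto the degree $n$ part of $\cH$. We have $Y^\el=\Hilb^n(\cC^\el/B^\el)$, with $Z$ corresponding to $F=I_Z^\dagger$. Let $Y_0\subset Y^\el$ be the open subset where $Z$ lies in the smooth locus of $\Gamma$.

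For a vector bundle $G$ on a smooth family of curves, let $G^{(n)}$ be the $\mathfrak{S}_n$-invariant direct image of $G^{\boxtimes n}$ on the symmetric power. Locally it is a sum of structure sheaves of products of symmetric powers. So it is locally free and commutes with base change. It also commutes with Frobenius direct image. For a line bundle $A$ we have $A^{(n)}=\Nm_Z(A)$ and $(G\otimes A)^{(n)}=G^{(n)}\otimes A^{(n)}$. Thus $\bE^{(n)}$ is a vector bundle on $\cN\times_{B^{(1)}}Y_0^{(1)}$, and
\begin{equation}\label{eq:reduction}
\bE^{(n)}/\hbar\cong(1\times\Fr)_*\cP.
\end{equation}

Call an open subset $U\subset Y^{(1)}\times\bA^1$ \emph{large} if it contains all points of codimension $\leq2$ in $Y^{(1)}\times0$. Its complement then has codimension $\geq3$ near $\hbar=0$. Take a large $U$ over which $\cN_U=\cN\times_{B^{(1)}\times\bA^1}U$ is flat with local complete intersection fibers of dimension $\gamma-1$. We will shrink $U$ freely, keeping it large. Let $\cK$ be the reflexive extension of $\bE^{(n)}$ to $\cN_U$; Step 1 below shows that $Y_0$ is big.

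\begin{prop}\label{prop:K}
After shrinking $U$, the isomorphism \eqref{eq:reduction} extends to an isomorphism $\cK/\hbar\cong(1\times\Fr)_*\cP$.
\end{prop}

\begin{proof}
\emph{Step 1: points of codimension two.} A point of $Y^\el\setminus Y_0$ is a subscheme $Z$ containing a singular point $z$ of $\Gamma$. If $F$ is invertible, this is one condition on $\Gamma$ and one on $s$. Otherwise $F$ itself lies in codimension two. So $Y_0$ is big.

At a point of codimension two in $Y\setminus Y_0$, Lemma \ref{lem:codim} shows that $\Gamma$ is integral and $z$ does not lie over $D$. Moreover $s$ is general, subject to $s(z)=0$ in the invertible case. Since $n\gg0$, it follows that $z$ is the only singular point of $\Gamma$ in $Z$. It also follows that the component $Z_1$ of $Z$ at $z$ embeds in $C$. Indeed, in the invertible case its tangent space is a non-vertical line, and in the nodal case it is reduced.

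By Lemma \ref{lem:chart}, we may assume that $(1\times\Fr)_*\cP$ is MCM. By Lemma \ref{lem:depth} and properness, it suffices to show that $\cK$ is MCM at the points $(E,Z)$ of the special fiber where $Z$ is as above and $E$ is invertible. Indeed, the remaining points have codimension $\geq3$ in the special fiber, by irreducibility of compactified Jacobians. \'Etale locally, $\cK$ is the tensor product of a vector bundle coming from $Z\setminus Z_1$ with the analogous sheaf for $Z_1$. So we replace $n$ by the length $e$ of $Z_1$. We work near a closed point $(E,Z_1)$ of
\[
X=T\times_{B^{(1)}}\Hilb^e(\cC/B)^{(1)},
\]
where $T\to\cN$ is a smooth chart. Let $X_0=\{\hbar=0\}$.

\emph{Step 2: a presentation.} Let $t$ be a coordinate on $C$ at the image of $z$, and let $\xi=\hbar\partial_t$. Since $E$ is invertible, $\bE$ has a cyclic vector $v$ near this point. So $\bE=\cA/\cA f$ with $f=f(t,\xi)$ monic of order $r$.

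Let $\Sigma=\Sym^e(C\setminus D)$. Its cotangent bundle is the open subset of $\Hilb^e(S)$ consisting of subschemes which embed in $C\setminus D$. Let $\cD$ be the algebra of crystalline $\hbar$-differential operators on $T\times\Sigma$ relative to $T$. It is a locally free algebra on $T\times T^*\Sigma^{(1)}$, whose reduction modulo $\hbar$ is the Frobenius direct image of the structure sheaf \cite{BMR}.

Let $u\colon C\times\Sym^{e-1}C\to\Sym^eC$ be the universal divisor. Then $u^*\cD$ has an $\hbar$-connection, and has the basis $1,t,\dots,t^{e-1}$ over $\cD$. Letting $f$ act along the factor $C$, write $f\cdot1=\sum_{j<e}t^jf_j$ with $f_j\in\cD$. These are the operators of quantum separation of variables, cf.\ \cite{BT}. Put
\[
\cK'=\cD\Big/\sum_j\cD f_j.
\]
Modulo $\hbar$, the $f_j$ are the coefficients of the equation of the spectral curve restricted to the universal subscheme. So $\cK'/\hbar$ is the Frobenius direct image of the structure sheaf of the relative Hilbert scheme. It is an MCM sheaf on $X_0$. We replace $\cK'$ by its restriction to $X$, which does not change $\cK'/\hbar$.

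\emph{Step 3: comparison.} Pull back to $C^e$ minus the diagonals. There $f(t_i,\xi_i)=\sum_jt_i^jf_j$, and the Vandermonde matrix is invertible. So the $f_j$ generate the same left ideal as the $f(t_i,\xi_i)$, and $\cK'=\bE^{\boxtimes e}$.

We claim that the resulting identification $\cK'\cong\bE^{(e)}$ extends across every point of $X_0$ at which the subscheme lies in the smooth locus of $\Gamma$. Both sides factor over the connected components of the subscheme, so we may assume it is non-reduced and supported at one point. As it embeds in $C$, the map $\Gamma\to C$ is \'etale at that point. \'Etale locally, the corresponding sheet splits off a summand $\bE_1\subset\bE$, which is a line bundle with $\hbar$-connection. Then $\bE^{(e)}=\Nm(\bE_1)$ has a regular $\hbar$-connection on $\Sigma$, whose connection form is the trace of that of $\bE_1$. The norm of the image of $v$ in $\bE_1$ is killed by the $f_j$, because this holds off the diagonals. We get a map $\cK'\to\bE^{(e)}$ which is an isomorphism modulo $\hbar$. Its target is flat over $k[\hbar]$, so it is an isomorphism near $X_0$. This proves the claim.

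In particular, $\cK'$ is flat over $k[\hbar]$ at the generic points of $X_0$. The surjections $\cK'/\hbar\to\hbar^i\cK'/\hbar^{i+1}\cK'$ are thus generically injective, hence injective. So $\cK'$ is flat over $k[\hbar]$ and MCM along $X_0$. It agrees with $\cK$ on a big open subset of a neighborhood of $X_0$, so it equals $\cK$ there.
\end{proof}

On $\cN$ we again write $\lambda=\det R\Gamma(C,\bE)$ and $W=\bigotimes\bE_{x_i}$. Define
\[
\cW=R^\gamma q_*(\lambda^m\otimes W\otimes\cK),\qquad q\colon\cN_U\to U.
\]

\begin{cor}\label{cor:W}
If $\cV_m$ is good everywhere on $\cH$, then $\cW$ is good at every point of $Y^{(1)}\times0$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:K} and base change, $\cW/\hbar=\Fr_*(\cV_m|_Y)$. The Frobenius of $Y$ is finite and flat. So after shrinking $U$, this is the restriction of a vector bundle on $Y^{(1)}$.

At a generic point of $Y^{(1)}\times0$, the sheaf $\cK$ is locally free. The reduction modulo $\hbar$ of $Rq_*(\lambda^m\otimes W\otimes\cK)$ is concentrated in degree $\gamma$ there, because on a Jacobian $\lambda^{-1}$ is ample and $W$ is filtered by algebraically trivial line bundles. Hence $\cW$ is locally free at these points. Its fiber dimension along $U\cap\{\hbar=0\}$ thus equals its generic rank, so it is locally free there. By Lemma \ref{lem:depth}, its reflexive extension is locally free along all of $Y^{(1)}\times0$.
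\end{proof}

\subsection{The generic fiber of the deformation}
Let $K$ be an algebraic closure of $k((\hbar))$. Let $\widehat{B}$ be the spectrum of the completed local ring of $B^{(1)}_K$ at $0$, with spectral curve $\widehat{\cC}$. It is flat over $B^{(1)}\times\bA^1$. The next lemma is a form of the logarithmic Cartier transform \cite{Sc,dCZ}. It is the only place where $D$ must be reduced.

\begin{lemma}\label{lem:S}
There is an $\cA$-module $\bS$ on $\widehat{\cC}$ which is invertible as a sheaf on $C\times_{C^{(1)}}\widehat{\cC}$, hence locally free of rank $p$ on $\widehat{\cC}$, such that $E\mapsto\bS\otimes E$ is an open and closed immersion of $\cH^{(1)}$ into $\cN$ over $\widehat{B}^\el$. Up to line bundles from the base,
\begin{equation}\label{eq:level}
\lambda(\bS\otimes E)\cong\lambda(E)^p\otimes\langle E,\det\bS\rangle,\qquad(\bS\otimes E)_{x_i}\cong E_{x_i^{(1)}}.
\end{equation}
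\end{lemma}

\begin{proof}
We first work on the formal completion of $\widehat{\cC}$ along its closed fiber. Locally on $C$, choose an \'etale coordinate $t$ vanishing exactly on $D$. The generator $\xi=t\partial_t$ of $T_C(-D)$ satisfies $\xi^{[p]}=\xi$, and $[\xi,t]=\hbar t$ in $\cA$. The central element $\xi^p-\hbar^{p-1}\xi$ is the fiber coordinate of $S^{(1)}$, so it is topologically nilpotent. As $\hbar$ is a unit, it equals $\zeta^p-\hbar^{p-1}\zeta$ for a unique topologically nilpotent function $\zeta$.

Then $(\xi-\zeta)/\hbar$ equals its own $p$-th power. This gives orthogonal idempotents $e_i$, $i\in\mathbb{F}_p$, with $te_i=e_{i+1}t$. The projective module $\cA e_0$ has the basis $e_0,te_0,\dots,t^{p-1}e_0$ over the center $\cO$, and its endomorphism ring is $\cO$. Away from $D$ we have $\cA=\mathcal{E}nd(\cA e_0)$, so any two such modules are locally isomorphic there.

Choose a cover of $C$ in which each point of $D$ lies in only one open set. The obstruction to gluing the modules $\cA e_0$ lies in $H^2(\cO^\times)$ for the Zariski topology. It vanishes, since the space has dimension one. By Grothendieck's existence theorem we obtain $\bS$ on $\widehat{\cC}$, locally projective over $\cA|_{\widehat{\cC}}$, with $\mathcal{E}nd_\cA(\bS)=\cO$.

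The functor $\bS\otimes-$ is therefore fully faithful. It preserves the spectral curve, since locally $\bS\otimes E$ is $\Fr^*E$ with $p$-curvature $\Fr^*\theta$. Its image is given by the open condition that $\bS\otimes\mathcal{H}om_\cA(\bS,\bE)\to\bE$ be an isomorphism. The image is closed by properness. For the first formula in \eqref{eq:level}, filter $\bS$ by line bundles and use bimultiplicativity. The second holds because a line bundle on a finite $\widehat{B}$-scheme is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
By Lemma \ref{lem:one}, it suffices to pass from $m$ to $pm$. As $k$ is perfect, we may prove the statement for $pm$ on the Frobenius twist $\cH^{(1)}$.

The locus where $\cV_{pm}$ is not good is closed and invariant under scaling of the Higgs field. A Higgs bundle specializes to the sum of its Harder--Narasimhan factors, and each factor has a semistable nilpotent limit under scaling. So it suffices to prove goodness at a point $F^\circ\in\cH^{(1)}$ which is a direct sum of nilpotent semistable Higgs bundles. We may assume that $pm$ divides $b+\deg F^\circ$, since otherwise $\cV_{pm}=0$ there.

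Let $\tau$ be the automorphism $F\mapsto F\otimes(\det\bS)^m$ of the stack of all Higgs bundles over $\widehat{B}$, and put $F=\tau^{-1}(F^\circ_K)$. Tensoring with a line bundle on the nilpotent spectral curve shifts all slopes by the same amount. So $F$ lies in $\cH^{(1)}$, and it is again a sum of nilpotent semistable Higgs bundles. Twisting $\bS$ by a negative line bundle from $C^{(1)}$, we may assume that $n=\deg F$ is large. Form $Y$ for this $n$.

The object $F$ is defined over a finite extension of $k((\hbar))$. By Langton's theorem, applied to each summand, it extends to a point of $\cH^{(1)}$ over the valuation ring. Lift this point along the smooth surjection from $Y^{(1)}$. We obtain a $K$-point $y$ of $Y^{(1)}\times\bA^1$, lying over $F$, which specializes into $\hbar=0$. By Corollary \ref{cor:W} and openness, $\cW$ is good at $y$.

Now base change to $\widehat{B}$. On the open and closed substack of $\cN$ from Lemma \ref{lem:S}, we have $\bE^{(n)}=\bS^{(n)}\otimes\cP$ over $Y_0^{(1)}$. The reflexive extension $\cS$ of $\bS^{(n)}$ to the regular space $Y^{(1)}\times_{B^{(1)}}\widehat{B}$ is locally free outside codimension three. Where it is locally free, $\cK=\cS\otimes\cP$, as both sides are reflexive. By \eqref{eq:bilinear} and \eqref{eq:level},
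\[
\lambda(\bS\otimes E)^m\otimes\cP(E,F)\cong\lambda(E)^{pm}\otimes\cP(E,\tau F).
\]
So near $y$ and outside codimension three, $\cS\otimes\tau^*\cV_{pm}$ is a direct summand of $\cW$. This summand is good at $y$. It follows that $\tau^*\cV_{pm}$ is locally free outside codimension three, and then good at $y$ by Lemma \ref{lem:tensor}. By flat descent, $\cV_{pm}$ is good at $F^\circ$.
\end{proof}

\subsection{Flatness}
\begin{thm}\label{thm:flat}
For every $\chi'$, the sheaf $\cP$ on $\cM(\chi')\times_B\cH$ is flat over $\cH$.
\end{thm}

\begin{proof}
By \eqref{eq:bilinear}, it suffices to treat $\cP^\vee$. Let $m$ be a power of $p$ and $c\in\bZ$. We first show that
\begin{equation}\label{eq:test}
q_*(\lambda^{-m}\otimes W^\vee\otimes\delta^c\otimes\cP^\vee)
\end{equation}
is locally free on $\cH$. The factor $\delta^c$ amounts to replacing $F$ by $F(-cx_0)$, so let $c=0$. The sheaf \eqref{eq:test} is the direct image of its restriction to any big open subset, since $q$ is flat and $\cP^\vee$ is reflexive. On the invertible locus of $\cH^\el$ it is either zero or, by relative duality, the dual of $\cV_m$. So the claim follows from Proposition \ref{prop:good}.

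Let $T\to\cH$ be a smooth affine chart and $y\in\cM(\chi')$ a closed point. For a quasi-coherent sheaf $G$ on $\cM(\chi')$, let $\Gamma_y(G)$ be the $\cO(T)$-module of sections of $G\otimes\cP^\vee$ over $\Spec\cO_{M(\chi'),y}\times_BT$. Choose a section $\sigma$ of some $\Theta^j$ whose non-vanishing locus is an affine neighborhood of $y$ in $M(\chi')$. Choose $m_0$ such that infinitely many powers of $p$ are congruent to $m_0$ modulo $rj$. Inverting $\sigma$ and localizing, we see that
\[
\Gamma_y(\lambda^{-m_0}\otimes W^\vee\otimes\delta^c)
\]
is a filtered colimit of modules of the form \eqref{eq:test}. Hence it is flat, for all $W$ and $c$.

By Lemma \ref{lem:lift}, over $\cO_{M(\chi'),y}$ the bundle $\cU$ is a direct summand of $\cE_{x_i}^{\oplus N}$ for each $i$, because this is true at $y$. Also $(\det\cU)^{rj}$ is a power of $\delta$ there. So $\Gamma_y(\lambda^{-m_0}\otimes Q)$ is flat whenever $Q$ is the bundle associated with a finite sum of $\GL_N$-modules
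\begin{equation}\label{eq:Q}
(k^{N\vee})^{\otimes b}\otimes{\det}^{rjc}.
\end{equation}

Every finite-dimensional $\GL_N$-module $P$ embeds in such a sum. Indeed, let $\mathrm{St}$ be the Steinberg module of highest weight $(p^a-1)(N-1,\dots,1,0)$. For $a\gg0$, both $P\otimes\mathrm{St}$ and its dual have good filtrations, by Kempf's vanishing theorem. So $P$ embeds in the tilting module $P\otimes\mathrm{St}\otimes\mathrm{St}^\vee$. A tilting module is a summand of a sum of products of exterior powers of $k^{N\vee}$ and powers of $\det^{rj}$, and exterior powers embed in tensor powers.

The regular representation $\cO(\GL_N)$ is injective. So the inclusion of each finite-dimensional submodule factors through a sum of modules \eqref{eq:Q}. Thus $\Gamma_y(\lambda^{-m_0}\otimes\cO(\GL_N))$ is a filtered colimit, all of whose structure maps factor through flat modules. It is therefore flat. It is the module of sections of $\lambda^{-m_0}\otimes\cP^\vee$ on the localized frame bundle of $\cU$, which is affine. These schemes cover $\cM(\chi')\times_BT$ as $y$ varies.
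\end{proof}

\subsection{Families}\label{ss:families}
Let $\mathfrak{P}$ be the stack of pairs $(C,L)$ of genus $g$ and degree $l$. It is smooth over $\bZ$. The definition of $\cP$ and Lemma \ref{lem:chart} apply without change over a regular base, in particular over $\mathfrak{P}$.

\begin{prop}\label{prop:families}
There is an open substack $\mathfrak{P}^\circ\subset\mathfrak{P}$, containing all logarithmic pairs in all characteristics, over which $\cP$ on $\cM(\chi')\times_B\cH$ is flat over $\cH$ for all $\chi'$. Its restriction to a geometric point of $\mathfrak{P}^\circ$ is the Poincar\'e sheaf of that point.
\end{prop}

\begin{proof}
Twisting by $L$ reduces us to finitely many degrees. The non-flat locus is closed and invariant under scaling. As above, each of its points specializes, within its fiber over $\mathfrak{P}$, to a pair of sums of nilpotent semistable objects. By Langton's theorem its image in $\mathfrak{P}$ is stable under specialization, hence closed. Let $\mathfrak{P}^\circ$ be the complement.

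Let $R$ be a regular local ring, essentially of finite type over $\bZ$, with a family $(C,L)$ whose closed fiber is logarithmic of positive characteristic. We show by induction on $\dim R$ that $\cP_R$ is flat along the closed fiber. Theorem \ref{thm:flat} starts the induction. Let $t$ be a regular parameter. Over the charts of Lemma \ref{lem:chart} we have $\cP_R/t=\cP_{R/t}$. The complement of these charts has codimension $\geq3$ in the regular stack $\cH_{R/t}$. So by the inductive hypothesis, $\cP_{R/t}$ has depth $\geq3$ over it, near the closed fiber. Lemma \ref{lem:depth} gives $\cP_R/t=\cP_{R/t}$, and the local criterion gives flatness.

The stack of pairs $(C,D)$ is of finite type over $\bZ$, and the preimage of $\mathfrak{P}^\circ$ in it contains all points of positive characteristic. Hence this preimage is everything.

Finally, the restriction of $\cP$ to a geometric point of $\mathfrak{P}^\circ$ is flat over $\cH$. It therefore has depth $\geq2$ where $F$ is not invertible, and it equals $\langle E,F\rangle$ elsewhere. So it is the Poincar\'e sheaf.
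\end{proof}

For any family $\Spec R\to\mathfrak{P}^\circ$, we define $\cP$ by pull-back. Since $\cP$ is symmetric, Theorem \ref{thm:introflat} follows.

\section{Equivalences of quasi-BPS categories}

In this section, we prove Theorem \ref{thm:main} for all families in $\mathfrak{P}^\circ$. Until Subsection \ref{ss:base}, we work over an algebraically closed field of any characteristic and assume that $w+1-\gamma$ is prime to $r$. Then $M'=M(w+1-\gamma)$ is smooth and carries a universal sheaf $\cE$, which we fix. We regard $\cP$ as a sheaf on $M'\times_B\cH$, and define
\[
\Phi\colon D^b(M')\to\Perf(\cH),\qquad\Phi(A)=Rq_*(A\otimes^L\cP),\qquad\cP_E=\Phi(\cO_E).
\]
Let $\cO(1)$ be ample on $M'$. By flatness, $\Phi(\cO(m))$ is a vector bundle on each component of $\cH$ for $m\gg0$.

\subsection{Weights of the Poincar\'e sheaf}
\begin{prop}\label{prop:weights}
Let $\nu\colon B\Gm\to\cH$ be non-central. Then the $\nu$-weights of $\cP$, and hence of every $\Phi(A)$, lie in the open interval $(c_\nu-n_\nu/2,\,c_\nu+n_\nu/2)$. In particular, $\Phi(A)|_{\cM(\chi)}\in\bT^L(r,\chi)_w$.
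\end{prop}

\begin{proof}
Let $\nu$ be given by $F=\bigoplus F_i$, with $\nu_1>\nu_2>\cdots$. Let the $F_i$ vary. Each weight summand of $\cP$ is flat over the stack of the $F_i$. So a weight which occurs for $F$ also occurs for its generizations. By Lemma \ref{lem:codim}(1) and Bertini's theorem, we may thus assume that the supports $\Gamma_i$ are smooth and that $\Gamma=\bigcup\Gamma_i$ is nodal.

By Lemma \ref{lem:chart}, the fiber of $\cP$ over $F$ is MCM. So its weights can be read off on the dense locus of invertible stable sheaves $E$ on $\Gamma$. There the weight is $\sum\nu_i\deg E|_{\Gamma_i}$, and $\deg E=w$. We conclude as in \cite[Proposition 5.1]{PT}. Let $\Gamma'$ be a proper subcurve of rank $r'$. Stability of $E$ and \eqref{eq:chiO}, applied to $\Gamma'$ and its complement, give
\[
\Big|\deg E|_{\Gamma'}-\frac{r'}{r}w\Big|<\frac{l}{2}r'(r-r').
\]
Take $\Gamma'=\Gamma_1\cup\dots\cup\Gamma_j$, multiply by $\nu_j-\nu_{j+1}$, and sum over $j$.
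\end{proof}

\subsection{Hecke modifications}
Let $\cZ$ be the stack of inclusions $F'\subset F$ of objects of $\cH$ with $F/F'$ of length one, supported at a point $z\in S$. Consider the maps
\[
\pi=(z,F),\quad\pi'=(z,F')\colon\cZ\to\cC\times_B\cH\subset S\times\cH.
\]
Let $\cZ_1$, respectively $\cZ_0$, be the open substack where $\chi(F)=\chi$ and $F$, respectively $F'$, is semistable. Every length one modification of a semistable object lies in $\cH$. So $\pi\colon\cZ_1\to\cC\times_B\cM(\chi)$ and $\pi'\colon\cZ_0\to\cC\times_B\cM(\chi-1)$ are proper.

By Lemma \ref{lem:codim}(2), these are smooth base changes of the maps which send a matrix with an invariant hyperplane, respectively line, to the matrix with the corresponding eigenvalue. Hence $\cZ$ is smooth. Both maps are isomorphisms where the eigenspace has dimension one. Where it has dimension $j\geq2$, the fiber is $\bP^{j-1}$ and the locus has codimension $j^2-1$.

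\begin{prop}\label{prop:hecke}
For $E\in M'$, there are isomorphisms
\begin{align*}
R\pi_*L\pi'^*\cP_E&\cong E^\dagger\boxtimes\cP_E&&\text{on }S\times\cM(\chi),\\
R\pi'_*L\pi^*\cP_E&\cong E\boxtimes\cP_E&&\text{on }S\times\cM(\chi-1).
\end{align*}
\end{prop}

\begin{proof}
The two proofs are the same, and we give the first. It suffices to show that $R\pi_*\pi'^*\cP\cong\cE^\dagger\otimes\cP$ on $M'\times S\times\cM(\chi)$, and then to take the derived restriction to $E$. No higher Tor appears here, since $\cP$ is flat over $\cH$ and $\cE^\dagger$ is flat over $M'$.

For $m\gg0$, put $\cG=\pi'^*\Phi(\cO(m))$ and $\cG'=q_*(\cE^\dagger\otimes\cP(m))$. The first is a vector bundle on $\cZ_1$. The second is MCM on $X=\cC\times_B\cM(\chi)$, because its direct image to $C\times\cM(\chi)$ is locally free by flatness. On the big open subset where $F$ is invertible and $z$ is a smooth point, we have $F'=F(-z)$, and \eqref{eq:bilinear} identifies $\cG$ with $\cG'$. It is enough to show that this extends to an isomorphism $R\pi_*\cG\cong\cG'$. Indeed, such extensions are unique, hence compatible with the graded module structure as $m$ varies.

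This is clear where $\pi$ is an isomorphism. Localize at any other point $x$ of a smooth chart of $X$. Let $c$ be its codimension and $f\geq1$ the dimension of its fiber, so that $c\geq2f+1$. By induction on $c$, the isomorphism holds on the punctured spectrum $U$. The fiber has codimension $\geq c-f$ in the smooth stack $\cZ_1$. So the map $(R^i\pi_*\cG)_x\to H^i(U,\cG')$ is bijective for $i=0$ and injective for $i\leq f$. Its target is $\cG'_x$ for $i=0$, and vanishes for $0<i\leq f$, since $f\leq c-2$. Its source vanishes for $i>f$.
\end{proof}

\subsection{Orthogonality and the equivalence}
\begin{prop}\label{prop:orth}
If $E_1\neq E_2$ in $M'$, then $R\Hom_{\cM(\chi)}(\cP_{E_1},\cP_{E_2})=0$.
\end{prop}

\begin{proof}
Consider the perfect complex $G=L\pi^*\cP_{E_1}^*\otimes L\pi'^*\cP_{E_2}$ on $\cZ$. By Proposition \ref{prop:hecke}, its direct image from $\cZ_1$ to $S$ is
\begin{equation}\label{eq:Z1}
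R\Hom_{\cM(\chi)}(\cP_{E_1},\cP_{E_2})\otimes E_2^\dagger.
\end{equation}
The map $\pi'\colon\cZ_0\to S\times\cM(\chi-1)$ is a small resolution of a divisor with normal bundle $L^r$. So its relative dualizing complex is $L^r[-1]$. Also $E_1^\dagger=R\mathcal{H}om_S(E_1,L^{-r})[1]$. By Grothendieck duality and Proposition \ref{prop:hecke}, the direct image of $G$ from $\cZ_0$ to $S$ is therefore
\begin{equation}\label{eq:Z0}
R\Hom_{\cM(\chi-1)}(\cP_{E_1},\cP_{E_2})\otimes E_1^\dagger.
\end{equation}
There are no non-zero maps between the distinct stable sheaves $E_1^\dagger$ and $E_2^\dagger$. So it suffices to prove that \eqref{eq:Z1} and \eqref{eq:Z0} are isomorphic.

Regard $F'\subset F$ as a parabolic Higgs bundle. For $\alpha\in[0,1]$, a Higgs subbundle $F_1\subset F$ of rank $r_1$, with $F_1'=F_1\cap F'$, has slope
\[
\mu_\alpha(F_1)=\big(\alpha\chi(F_1)+(1-\alpha)\chi(F_1')\big)/r_1.
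\]
Let $\cZ_\alpha$ be the stack of $\mu_\alpha$-semistable objects with $\chi(F)=\chi$. For $\alpha=0,1$ this agrees with the previous notation. For an object of $\cZ_\alpha$, the Harder--Narasimhan slopes of $F$ lie in $\mu_\alpha(F)+[0,1-\alpha]$, and those of $F'$ lie in $\mu_\alpha(F)+[-\alpha,0]$. So $\cZ_\alpha$ is an open substack of $\cZ$.

The stack $\cZ_\alpha$ changes at finitely many walls $\alpha$, where $\cZ_{\alpha\pm\varepsilon}\subset\cZ_\alpha$. The complement is a union of Harder--Narasimhan strata for $\mu_{\alpha\pm\varepsilon}$. The filtrations have two steps, since exactly one graded factor contains $F/F'$. Write $(F_1'\subset F_1)$ for the subobject and $(F_2'\subset F_2)$ for the quotient, and let $\nu$ act with weight $-1$ on the latter. Taken in the usual order, these are strata in the sense of Lemma \ref{lem:stratum}, relative to $S$. The fibers of $\rho$ are $R\Hom(F_2,F_1')[1]$, and the normal bundle is $R\Hom(F_1,F_2')[1]$, of rank $lr_1r_2=n_\nu$.

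By Proposition \ref{prop:weights}, the weights of $\cP_{E_1}$ at $F_1\oplus F_2$ and those of $\cP_{E_2}$ at $F_1'\oplus F_2'$ lie in the same open interval of length $n_\nu$. So the weights of $G$ are less than $n_\nu$. Apply Lemma \ref{lem:stratum} over affine open subsets of $S$. It shows that the direct images of $G$ from $\cZ_\alpha$ and from $\cZ_{\alpha\pm\varepsilon}$ agree. Passing from $\alpha=0$ to $\alpha=1$ completes the proof.
\end{proof}

\begin{thm}\label{thm:field}
For every $\chi$, the functor $\Phi\colon D^b(M')\to\bT=\bT^L(r,\chi)_w$ is an equivalence.
\end{thm}

\begin{proof}
Embed $\bT$ in $D^b(J)$ by Proposition \ref{prop:serre}. Then $\Phi$ becomes an integral functor between smooth varieties, whose kernel has support proper over both. So it has both adjoints. We use the argument of Bondal--Orlov and Bridgeland \cite{Br}. Let $\mathcal{Q}$ be the kernel of $\Phi^L\Phi$, where $\Phi^L$ is the left adjoint. Its derived restriction $\mathcal{Q}_E=\Phi^L\Phi(\cO_E)$ satisfies
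\[
\Ext^i(\mathcal{Q}_E,\cO_{E'})=\Ext^i_{\cM(\chi)}(\cP_E,\cP_{E'}).
\]
This vanishes for $E\neq E'$ by Proposition \ref{prop:orth}. On $\cM(\chi)$, the object $\cP_E$ is a non-zero sheaf, because $\cP$ is also flat over $M'$. So the groups vanish for $i<0$, and by Proposition \ref{prop:serre} for $i>\gamma+\dim B=\dim M'$.

By \cite[Lemmas 4.2, 4.3]{Br}, whose proofs are valid in any characteristic, each $\mathcal{Q}_E$ is then a sheaf supported at $E$, and $\mathcal{Q}$ is a sheaf flat over $M'$. The length of $\mathcal{Q}_E$ is thus locally constant. It equals one when the spectral curve is smooth \cite{Mu}, hence always. The counit $\mathcal{Q}_E\to\cO_E$ is non-zero, so it is an isomorphism. Therefore $\Phi$ is fully faithful.

The image of $\Phi$ is admissible in $\bT$, and its left and right orthogonals coincide by Proposition \ref{prop:serre}. So it is an orthogonal summand. It contains the vector bundle $\Phi(\cO(m))$ for $m\gg0$, and Proposition \ref{prop:indec} shows that it is all of $\bT$.
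\end{proof}

\subsection{Arbitrary base rings}\label{ss:base}
Let $R$ be noetherian and let $(C,L)$ be given by a map $\Spec R\to\mathfrak{P}^\circ$.

\begin{thm}\label{thm:base}
If $w+1-\gamma$ or $\chi$ is prime to $r$, the integral functor with kernel $\cP$ is a $B$-linear equivalence \eqref{eq:conj}.
\end{thm}

\begin{proof}
The sheaf $\cP$ on $\cM(w+1-\gamma)\times_B\cM(\chi)$ has scalar weights $(\chi+\gamma-1,w)$. It is flat over $R$, so it is perfect on the product of the two stacks over $R$.

Suppose that $w+1-\gamma$ is prime to $r$. The functor takes values in $\bT^L(r,\chi)_w$ by Proposition \ref{prop:weights}. Compose it with the embedding in $\Perf(J)$ from Proposition \ref{prop:serre}. By Grothendieck duality, the composition has a right adjoint which commutes with base change in $R$. The cones of the unit, and of the counit on objects of $\bT^L(r,\chi)_w$, are perfect complexes. They vanish on all geometric fibers by Theorem \ref{thm:field}, so they vanish.

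Suppose now that $\chi$ is prime to $r$. By the first case, $\cP$ defines an equivalence in the opposite direction,
\[
\Psi\colon\bT^L(r,\chi)_{-w}\to\bT^L(r,w+1-\gamma)_{\chi+\gamma-1}.
\]
Let $\Phi$ be the integral functor in \eqref{eq:conj}. The proof of Proposition \ref{prop:serre}, applied over affine charts of $\cM(\chi)$, shows that $\Phi$ can be computed on the scheme $J$ of $\cM(w+1-\gamma)$. So its values are perfect. By the projection formula, $G\mapsto\Phi(G^*)^*$ is left adjoint to $\Psi$. Hence $\Phi$ is an equivalence.
\end{proof}

\begin{cor}\label{cor:all}
Suppose that $C(R)\neq\emptyset$. Under the BPS condition, there is a $B$-linear equivalence $\bT^L(r,\chi)_w\simeq\Perf(M(1))$, and Conjecture \ref{conj} holds.
\end{cor}

\begin{proof}
Use a section of $C$ to define $\delta$. The line bundles $\lambda$ and $\delta$ on $\cM(v)$ have weights $v$ and $r$. So if $v$ is prime to $r$, then $\bT^L(r,v)_j\simeq\Perf(M(v))$ for every $j$.

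On $\cM(\chi)$, the $\nu$-weight of $\lambda$ is $\frac{\chi}{r}\sum r_i\nu_i$. Thus tensoring with $\lambda^a$ identifies $\bT^L(r,\chi)_w$ with $\bT^L(r,\chi)_{w+a\chi}$. By the BPS condition and the Chinese remainder theorem, we can choose $a$ such that $v=w+a\chi+1-\gamma$ is prime to $r$. Applying Theorem \ref{thm:base} twice, we get
\[
\bT^L(r,\chi)_{w+a\chi}\simeq\Perf(M(v))\simeq\bT^L(r,1)_{w+a\chi}\simeq\Perf(M(1)).
\]
Finally, $r$ divides $2(1-\gamma)$. So the triple on the left of \eqref{eq:conj} also satisfies the BPS condition, and both sides are equivalent to $\Perf(M(1))$.
\end{proof}

\end{document}
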